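\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title[A gap for the covering radii of unimodular lattices]{A gap for the covering radii of unimodular lattices, long shadows, and Euclidean minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The squared covering radius of $\Z^n$ is $n/4$. We prove that the squared covering radius of a unimodular lattice of rank $n$ without vectors of norm $1$ is at most $5n/22$. The same bound holds for the dual of any integral lattice without such vectors. The proof combines the valence formula for theta functions with a new transference inequality, which holds for all lattices. Applied to the characteristic coset, the bound answers Elkies' question on long shadows and limits the rank of the definite intersection forms bounded by a rational homology sphere. We also show that certain totally real fields of small root discriminant have Euclidean minima exponentially below the bound conjectured by Minkowski.
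\end{abstract}

\maketitle

\section{Introduction}

Several results and conjectures in the geometry of numbers say that the holes of the cubic lattice $\Z^n$ are as deep as possible. Its deepest hole $(\frac12,\dots,\frac12)$ has squared distance $n/4$ from the lattice. Shapira and Weiss \cite{SW} asked whether $n/4$ bounds the squared covering radius $\mu(L)^2$ of every stable lattice $L$ of rank $n$, and showed that this would imply Minkowski's conjecture on products of linear forms. Regev and Stephens-Davidowitz \cite{RS} obtained such a bound up to logarithmic factors from their reverse Minkowski theorem (see \cite{LRR} for recent work on the latter). Unimodular lattices are stable, and each has a distinguished hole, given by half of a characteristic vector. Elkies \cite{Elkies1} proved with theta functions that this hole has squared depth at most $n/4$, with equality only for $\Z^n$. In \cite{Elkies2} he asked whether a lattice that comes close to equality must be the sum of a cubic lattice and a lattice of bounded rank.

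In this paper we solve this stability problem for all holes at once, with a bound of the right order of magnitude. We describe the main result and two of its consequences.

\subsection*{A gap below the covering radius of $\Z^n$}
We show that every unimodular lattice $L$ of rank $n$ without vectors of norm $1$ satisfies
\begin{equation}\label{eq:main}
\mu(L)^2\le \frac{5n}{22}.
\end{equation}
More generally, the bound holds for the dual of any integral lattice without vectors of norm $1$ (see Theorem~\ref{thm:gap}). Thus a unimodular lattice with $\mu(L)^2\geq n/4-\delta$ is the orthogonal sum of a cubic lattice and a lattice of rank at most $44\delta$. To our knowledge, \eqref{eq:main} was not known with any constant smaller than $1/4$. We do not determine the best constant, which is at least $15/92$.

For the proof we compare $\mu(L)^2$ with the mean squared distance $G(L)$ from a point to the lattice. Autissier \cite{Autissier} and Magazinov \cite{Magazinov} proved that $\mu^2\le 3G$ for every lattice. For unimodular lattices one has $G\le n/12$, which is a special case of a height inequality of de Jong and Shokrieh \cite{dJS}. Together these give $\mu^2\le n/4$. The constant $1/12$ cannot be lowered by excluding vectors of norm $1$ (see Example~\ref{ex:Dn}), so the gain has to come from the constant $3$. Our main tool is the inequality
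\[
\mu(\Lambda)^2\le 2.17\,G(\Lambda)+\frac{9n}{10\pi^2 m},
\]
which holds for every lattice $\Lambda\subset\R^n$ whose dual has minimum $m$ (see Theorem~\ref{thm:transference}). We obtain it by running the heat flow on the autocorrelation of the rounding error of $\Lambda$.

\subsection*{Long shadows and definite four-manifolds}
Let $N_k$ be the supremum of the ranks $n$ of unimodular lattices which have no vectors of norm $1$ and no characteristic vectors of norm less than $n-8k$. Elkies' question is whether $N_k$ is finite for every $k$. He proved $N_1=23$. Gaulter \cite{Gaulter1,Gaulter2} showed that $N_2\le 89$ and $N_3\le 8388630$, and Nebe and Venkov \cite{NV} treated $k=2$ for lattices without roots. From \eqref{eq:main} we get
\[
23k\le N_k\le 88k
\]
for all $k$ (see Corollary~\ref{cor:shadow}, and Remark~\ref{rem:MP} for a comparison with recent work on theta divisors). Since our bound does not involve the determinant, it also shows that a rational homology $3$-sphere smoothly bounds only finitely many definite lattices, up to diagonal summands (see Corollary~\ref{cor:manifolds}).

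\subsection*{Euclidean minima of totally real fields}
Minkowski's conjecture predicts that the Euclidean minimum of a totally real field $K$ of degree $n$ and discriminant $D$ satisfies $M(K)\le 4^{-n/2}\sqrt{D}$. Suppose that the different of $K$ has a totally positive generator and that $D<n^n$. We show that then
\[
M(K)\le \Big(\frac{5}{22}\Big)^{n/2}\sqrt{D},
\]
and that $5/22$ can be replaced by $1/6+o(1)$ if $D^{1/n}=o(n)$ (see Theorem~\ref{thm:euclid}). This application needs \eqref{eq:main} at arbitrary points.

\medskip

Section~2 collects the background on lattices and theta functions. The transference inequality and the gap are proved in Sections~3 and~4, and the last two sections contain the applications.

\section{Preliminaries}

All lattices in this paper have full rank in a Euclidean space $\R^n$ with inner product $\langle\cdot,\cdot\rangle$. The \emph{norm} of a vector $x$ is $|x|^2=\langle x,x\rangle$, and the \emph{minimum} of a lattice is the least norm of its non-zero vectors. We write $e(z)=e^{2\pi i z}$.

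\subsection{Covering radii and second moments}
Let $\Lambda\subset\R^n$ be a lattice with dual lattice $\Lambda^*$, and let $d(x)$ be the distance from $x\in\R^n$ to $\Lambda$. The \emph{covering radius} and the \emph{second moment} of $\Lambda$ are
\[
\mu(\Lambda)=\max_{x}d(x)\qquad\text{and}\qquad G(\Lambda)=\int_{\R^n/\Lambda}d(x)^2\,dx .
\]
Here and below, $dx$ is the Haar measure of total mass $1$. Both $\mu^2$ and $G$ are additive under orthogonal sums, and neither increases when $\Lambda$ is enlarged.

Outside a locally finite union of pieces of hyperplanes, namely the walls of the Voronoi cells, each $x$ has a unique nearest point $g(x)\in\Lambda$. We call
\[
r(x)=x-g(x)
\]
the \emph{rounding error}. It is bounded, odd and $\Lambda$-periodic, and it satisfies $|r(x)|=d(x)$. Almost everywhere it is the gradient of the Lipschitz function $d^2/2$. For $a\in\Lambda^*$ let $\hat r(a)\in\C^n$ be its Fourier coefficient, and put $\nu(a)=|\hat r(a)|^2$. Since $r$ is real and odd, Parseval's identity gives
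\begin{equation}\label{eq:parseval}
\nu(0)=0,\qquad \nu(-a)=\nu(a),\qquad \sum_{a\in\Lambda^*}\nu(a)=G(\Lambda).
\end{equation}
We will also use that
\begin{equation}\label{eq:convex}
\varphi(x)=\tfrac12\big(|x|^2-d(x)^2\big)=\max_{v\in\Lambda}\big(\langle x,v\rangle-\tfrac12|v|^2\big)
\end{equation}
is convex, being a maximum of affine functions.

\subsection{Integral lattices}
A lattice $L$ is \emph{integral} if $L\subset L^*$, and \emph{unimodular} if $L=L^*$. In an integral lattice every vector of norm $1$ spans an orthogonal summand. Hence $L=\Z^{n-n_0}\oplus L_0$, where $L_0$ has rank $n_0$ and no vectors of norm $1$. We call $L_0$ the \emph{reduced part} and $n_0$ the \emph{reduced rank} of $L$.

A vector $w\in L^*$ is a \emph{characteristic covector} if $\langle w,v\rangle\equiv|v|^2\pmod 2$ for all $v\in L$. These vectors form a coset of $2L^*$. If $L$ is unimodular, they are called characteristic vectors, and their halves form the \emph{shadow} of $L$.

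We need one fact about gluing (see \cite{OwensStrle}, Proposition~3.1): if $L$ is integral of rank $n$, then the orthogonal sum $L^{\oplus4}$ is contained in a unimodular lattice of rank $4n$.

\subsection{Theta functions and the second moment}
Let $L$ be unimodular of rank $n$, and fix a characteristic vector $w$. For $a,b\in\R^n$ and $\tau$ in the upper half-plane $\HH$ we put
\[
\vartheta_{a,b}(\tau)=\sum_{x\in L+a+w/2}e\big(\tfrac12\tau|x|^2+\langle x,b+w/2\rangle\big).
\]
Up to a constant of modulus $1$, this function depends only on $a$ and $b$ modulo $L$. The defining congruence of $w$ and Poisson summation give, respectively,
\begin{equation}\label{eq:theta}
|\vartheta_{a,b}(\tau+1)|=|\vartheta_{a,a+b}(\tau)|,\qquad
|\vartheta_{a,b}(-1/\tau)|=|\tau|^{n/2}\,|\vartheta_{b,-a}(\tau)|.
\end{equation}
As $y=\operatorname{Im}\tau\to\infty$, we have
\begin{equation}\label{eq:decay}
\vartheta_{a,b}(\tau)=O\big(e^{-\pi y\,d(a+w/2)^2}\big),
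\end{equation}
uniformly in the real part of $\tau$.

We do not claim the next proposition as new. For unimodular $L$ it is the lower bound of de Jong and Shokrieh \cite{dJS} for the height of a principally polarized abelian variety in terms of tropical moments, in the case of $E\otimes L$ for a non-isotrivial elliptic curve $E$ over a function field. We include a direct proof by the valence formula.

\begin{Proposition}\label{prop:moment}
If $L$ is an integral lattice of rank $n$, then $G(L^*)\le n/12$.
\end{Proposition}

\begin{proof}
Assume first that $L$ is unimodular. For a positive integer $q$ let $X_q=(q^{-1}L/L)^2$, and let $X_q'$ be the set of $(a,b)\in X_q$ for which $\vartheta_{a,b}$ does not vanish identically. By \eqref{eq:theta}, the maps $(a,b)\mapsto(a,a+b)$ and $(a,b)\mapsto(b,-a)$ permute $X_q'$. After choosing representatives we form
\[
F(\tau)=\prod_{(a,b)\in X_q'}\frac{\vartheta_{a,b}(\tau)}{\eta(\tau)^n},
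\]
where $\eta$ is the Dedekind eta function. This function is holomorphic on $\HH$ and not identically zero, and $|F|$ is invariant under $\SL_2(\Z)$. If $F$ tended to $0$ as $y\to\infty$, then $|F|$ would attain its maximum on $\HH$, so $F$ would be constant and hence zero. In view of \eqref{eq:decay} and $|\eta(\tau)|\sim e^{-\pi y/12}$, it follows that
\begin{equation}\label{eq:valence}
\sum_{(a,b)\in X_q'}d(a+w/2)^2\le\frac{n}{12}\,|X_q'|\le\frac n{12}\,|X_q|.
\end{equation}

If $a+w/2$ has a unique nearest lattice point, then the series $\vartheta_{a,b}$ has a single leading term, so $(a,b)\in X_q'$ for every $b$. The walls of the Voronoi cells form a closed null set in $\R^n/L$, and the points $a+w/2$ become equidistributed as $q\to\infty$. Therefore $|X_q'|/|X_q|\to1$. Dividing \eqref{eq:valence} by $|X_q|$ and letting $q\to\infty$, we obtain $G(L)\le n/12$.

For a general integral lattice $L$, choose a unimodular lattice $U\supset L^{\oplus4}$ of rank $4n$. Then $U=U^*\subset(L^*)^{\oplus4}$, and hence $4G(L^*)\le G(U)\le 4n/12$.
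\end{proof}

\section{A transference inequality for the covering radius}

Transference theorems, such as those of Banaszczyk \cite{Banaszczyk}, bound $\mu(\Lambda)^2$ by a multiple of $n^2/m$, where $m$ is the minimum of $\Lambda^*$. For bounded $m$ this is too large for our purpose by a factor of order $n$. The following inequality avoids this factor by taking the second moment into account. The lattice need not be integral.

\begin{Theorem}\label{thm:transference}
Let $\Lambda\subset\R^n$ be a lattice, and let $m$ be the minimum of $\Lambda^*$. For $u>0$ and $v\ge0$ put
\[
\kappa(u,v)=\sup_{y\ge1}\,|1-vy|\,e^{-uy}.
\]
Then
\begin{equation}\label{eq:general}
\mu(\Lambda)^2\le 2\big(1+\kappa(u,v)\big)\,G(\Lambda)+\frac{(u+v)\,n}{2\pi^2m}.
\end{equation}
In particular,
\begin{equation}\label{eq:special}
\mu(\Lambda)^2\le 2.17\,G(\Lambda)+\frac{9n}{10\pi^2m}.
\end{equation}
\end{Theorem}

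\begin{Remark}
The inequality $\mu^2\le3G$ of \cite{Autissier} and \cite{Magazinov} is an equality for $\Z^n$. Taking $v=0$ and letting $u$ grow slowly, we see from \eqref{eq:general} that $\mu^2\le(2+o(1))\,G$ along any sequence of lattices with $mG/n\to\infty$. We do not know whether the constant $2$ is optimal.
\end{Remark}

For the proof we fix a point $t\in\R^n$ and consider the function
\begin{equation}\label{eq:Phi}
\Phi(s)=ns+2G(\Lambda)-2\sum_{a\in\Lambda^*}\nu(a)\cos(2\pi\langle a,t\rangle)\,e^{-2\pi^2s|a|^2}.
\end{equation}
By \eqref{eq:parseval} it is continuous for $s\ge0$, and it can be differentiated termwise for $s>0$.

\begin{Lemma}\label{lem:Phi}
We have $\Phi(0)\ge d(t)^2$, and $\Phi'(s)\ge0$ for all $s>0$.
\end{Lemma}

\begin{proof}
By Parseval's identity,
\[
\Phi(0)=\sum_{a\in\Lambda^*}\nu(a)\,|e(\langle a,t\rangle)-1|^2=\int_{\R^n/\Lambda}|r(x+t)-r(x)|^2\,dx .
\]
The vector $r(x+t)-r(x)=t-g(x+t)+g(x)$ lies in $t+\Lambda$, so its norm is at least $d(t)^2$. This proves the first claim.

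Now let $s>0$, and let $\gamma$ be the centered Gaussian measure on $\R^n$ with covariance matrix $\frac s2I$. Convolution with $\gamma$ multiplies $e(\langle a,x\rangle)$ by $e^{-\pi^2s|a|^2}$. The function $\varphi$ in \eqref{eq:convex} is convex and of quadratic growth, so $\varphi*\gamma$ is smooth and convex. Its gradient is $x-(r*\gamma)(x)$. Its Hessian is therefore the $\Lambda$-periodic matrix valued function
\[
B(x)=I-2\pi i\sum_{a\in\Lambda^*\setminus\{0\}}\hat r(a)\,a^{T}\,e^{-\pi^2s|a|^2}\,e(\langle a,x\rangle),
\]
and $B(x)$ is real, symmetric and positive semidefinite for every $x$. The matrix $\hat r(a)a^T$ has squared Frobenius norm $\nu(a)|a|^2$. Applying Parseval's identity to the entries of $B$, we find
\[
\int_{\R^n/\Lambda}\tr\big(B(x)B(x+t)\big)\,dx
=n+4\pi^2\sum_{a\in\Lambda^*}|a|^2\,\nu(a)\cos(2\pi\langle a,t\rangle)\,e^{-2\pi^2s|a|^2}=\Phi'(s).
\]
The product of two positive semidefinite matrices has non-negative trace, so $\Phi'(s)\ge0$.
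\end{proof}

\begin{Example}
Let $\Lambda=\Z$ and $t=1/2$. Then $G(\Z)=1/12$ and $\nu(a)=1/(4\pi^2a^2)$ for $a\ne0$. Hence
\[
\Phi(0)=\frac16+\frac1{\pi^2}\sum_{a\ge1}\frac{(-1)^{a-1}}{a^2}=\frac14,\qquad
\Phi'(s)=\sum_{a\in\Z}(-1)^a e^{-2\pi^2sa^2}.
\]
So the first inequality of Lemma~\ref{lem:Phi} is an equality here. The second is the positivity of a classical theta function, which is also visible from its product expansion.
\end{Example}

\begin{proof}[Proof of Theorem \ref{thm:transference}]
Choose $t$ with $d(t)=\mu(\Lambda)$, and put
\[
s=\frac{u}{2\pi^2m},\qquad \alpha=\frac{v}{2\pi^2m}.
\]
Lemma~\ref{lem:Phi} gives $\mu(\Lambda)^2\le\Phi(0)\le\Phi(s)\le\Phi(s)+\alpha\Phi'(s)$. Writing $y_a=|a|^2/m$, we obtain from \eqref{eq:Phi} that
\[
\Phi(s)+\alpha\Phi'(s)=n(s+\alpha)+2G(\Lambda)-2\sum_{a\in\Lambda^*}\nu(a)\cos(2\pi\langle a,t\rangle)\,(1-vy_a)\,e^{-uy_a}.
\]
The term with $a=0$ vanishes, and $y_a\ge1$ for all other $a$. By \eqref{eq:parseval} the sum is thus at most $\kappa(u,v)G(\Lambda)$ in absolute value. This proves \eqref{eq:general}.

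For \eqref{eq:special} we take $u=1$ and $v=4/5$. The function $(1-\frac45y)e^{-y}$ decreases on $[1,\frac94]$ and then increases to $0$. Hence
\[
\kappa(1,\tfrac45)=\max\big(\tfrac15e^{-1},\ \tfrac45e^{-9/4}\big)=0.0843\ldots<0.085,
\]
and \eqref{eq:special} follows from \eqref{eq:general}.
\end{proof}

\section{The covering radii of lattices without vectors of norm $1$}

We now apply the transference inequality to the dual of an integral lattice. For unimodular $L$ the following theorem bounds the covering radius of $L$ itself.

\begin{Theorem}\label{thm:gap}
Let $L$ be an integral lattice of rank $n$, reduced rank $n_0$ and minimum $m$.
\begin{enumerate}
\item If $L$ has no vectors of norm $1$, then $\mu(L^*)^2\le 5n/22$.
\item In general we have
\[
\mu(L^*)^2\le\frac n4-\frac{n_0}{44}.
\]
\item In terms of the minimum we have
\[
\mu(L^*)^2\le\bigg(\frac16+\frac{1+\log(\pi^2m/3)}{2\pi^2m}\bigg)\,n .
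\]
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{rem:sharp}
\begin{enumerate}
\item The shorter Leech lattice $O_{23}$ is unimodular of rank $23$ and minimum $3$, and its shortest characteristic vectors have norm $15$ (see \cite{Elkies2}). The lattice $O_{23}^{\oplus k}$ of rank $n=23k$ therefore has $\mu^2\ge15n/92$. So the saving in the second item cannot be more than linear in $n_0$, and the best constant in the first item lies between $15/92=0.163\ldots$ and $5/22=0.227\ldots$\,.
\item Integrality enters the first item only through the two bounds $G(L^*)\le n/12$ and $m\ge2$. The conclusion holds for every lattice which satisfies them.
\end{enumerate}
\end{Remark}

\begin{Example}\label{ex:Dn}
There is no such gap for the second moment. Let $n\ge8$ be divisible by $4$, and let $D_n^+$ be generated by $h=(\frac12,\dots,\frac12)$ and the vectors in $\Z^n$ with even coordinate sum. This lattice is unimodular of minimum $2$, and it is contained in $\Z^n\cup(\Z^n+h)$. The squared distance from a uniformly random point of $\R^n/\Z^n$ to either of these two cosets is a sum of $n$ independent bounded variables with mean $1/12$. Consequently $G(D_n^+)=n/12-O(\sqrt n)$.
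\end{Example}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We use Theorem~\ref{thm:transference} with $\Lambda=L^*$. Then $\Lambda^*=L$ has minimum $m$, and $G(\Lambda)\le n/12$ by Proposition~\ref{prop:moment}. If $L$ has no vectors of norm $1$, then $m\ge2$, and \eqref{eq:special} gives
\[
\frac{\mu(L^*)^2}{n}\le\frac{2.17}{12}+\frac{9}{20\pi^2}<0.1809+0.0456<\frac5{22}.
\]
This is the first item. For the second, write $L^*=\Z^{n-n_0}\oplus L_0^*$. Since $\mu^2$ is additive, the first item yields
\[
\mu(L^*)^2\le\frac{n-n_0}4+\frac{5n_0}{22}=\frac n4-\frac{n_0}{44}.
\]
The third item is \eqref{eq:general} with $v=0$ and $u=\log(\pi^2m/3)>0$, for which $\kappa(u,0)=3/(\pi^2m)$.
\end{proof}

\section{Long shadows and definite four-manifolds}

Owens and Strle \cite{OwensStrle} extended the main theorem of \cite{Elkies1} to arbitrary determinants. They showed that every integral lattice of rank $n$ has a characteristic covector of norm at most $n-1+1/\det(L)$. Theorem~\ref{thm:gap} gives a saving proportional to the reduced rank.

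\begin{Corollary}\label{cor:shadow}
An integral lattice of rank $n$ and reduced rank $n_0$ has a characteristic covector of norm at most $n-n_0/11$. In particular, $23k\le N_k\le88k$ for all $k\ge1$.
\end{Corollary}

\begin{proof}
Let $w$ be a characteristic covector of $L$, and let $v\in L^*$ be nearest to $w/2$. Then $w-2v$ is characteristic, and its norm is at most $4\mu(L^*)^2\le n-n_0/11$. If $n_0=n$ and all characteristic vectors have norm at least $n-8k$, this gives $n\le88k$. The lattices $O_{23}^{\oplus k}$ from Remark~\ref{rem:sharp} show that $N_k\ge23k$.
\end{proof}

\begin{Remark}\label{rem:MP}
For the shadow alone, a better constant can be extracted from the recent work of Meng and Popa \cite{MP}. They bound the multiplicity of a point on an irreducible theta divisor in dimension $n$ by $(n+1)/2$. On the other hand, by the valence formula a shadow of minimal norm $n/4-2k$ produces a point of multiplicity at least $n-12k$ on the theta divisor of $E\otimes L$. This approach uses that the characteristic $(w/2,w/2)$ is fixed by the modular group, and it does not carry over to an arbitrary hole. We make no use of it here.
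\end{Remark}

Let $Y$ be an oriented rational homology $3$-sphere, and let $d_{\max}(Y)$ be the largest of its Heegaard Floer correction terms $d(Y,\mathfrak t)$. Let $X$ be a smooth compact oriented $4$-manifold with boundary $Y$ and negative definite intersection form. We write $L_X$ for $H_2(X,\Z)$ modulo torsion, equipped with the negative of this form. Ozsv\'ath and Szab\'o (\cite{OS}, Theorem~9.6) proved that
\begin{equation}\label{eq:OS}
c_1(\mathfrak s)^2+b_2(X)\le4\,d(Y,\mathfrak s|_Y)
\end{equation}
for every $\mathrm{Spin}^c$ structure $\mathfrak s$ on $X$. Choe and Park \cite{CP} showed that only finitely many reduced parts of lattices $L_X$ occur if $Y$ also bounds a positive definite $4$-manifold. This hypothesis can be dropped.

\begin{Corollary}\label{cor:manifolds}
The reduced rank of $L_X$ is at most $44\,d_{\max}(Y)$. For fixed $Y$, the reduced parts of the lattices $L_X$ lie in finitely many isometry classes.
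\end{Corollary}

\begin{proof}
Every characteristic covector $w$ of $L_X$ is the image of some $c_1(\mathfrak s)$, and then $c_1(\mathfrak s)^2=-|w|^2$. Thus Corollary~\ref{cor:shadow} and \eqref{eq:OS} give $n_0/11\le4d_{\max}(Y)$. The determinant of $L_X$ divides $|H_1(Y,\Z)|$, and there are only finitely many integral lattices of bounded rank and determinant.
\end{proof}

\section{Euclidean minima of totally real fields}

Let $K$ be a totally real number field of degree $n$ with ring of integers $\mathcal O_K$, different $\mathfrak d$ and discriminant $D$. Its \emph{Euclidean minimum} is
\[
M(K)=\sup_{x\in K\otimes\R}\ \inf_{y\in\mathcal O_K}|\Nm(x-y)|.
\]
Bayer-Fluckiger \cite{Bayer} bounded $M(K)$ by the covering radii of ideal lattices, and in this way verified Minkowski's bound $4^{-n/2}\sqrt D$ for several families of fields. Combining her method with Theorem~\ref{thm:gap}, we gain an exponential factor over Minkowski's bound.

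\begin{Theorem}\label{thm:euclid}
Suppose that $\mathfrak d$ has a totally positive generator.
\begin{enumerate}
\item If $D<n^n$, then $M(K)\le(5/22)^{n/2}\sqrt D$.
\item For every $\varepsilon>0$ there is a $c>0$, depending only on $\varepsilon$, such that $D^{1/n}\le cn$ implies $M(K)\le(1/6+\varepsilon)^{n/2}\sqrt D$.
\end{enumerate}
\end{Theorem}

\begin{Example}
By the Chinese remainder theorem there is an integer $b$ such that at least eight odd primes divide $b^2+1$ exactly once. By genus theory and the Golod--Shafarevich theorem, the field $K_0=\Q(\sqrt{b^2+1})$ then has an infinite tower of totally real unramified extensions. Since the unit $b+\sqrt{b^2+1}$ has norm $-1$, the different of $K_0$ has a totally positive generator. This element also generates the different of every field $K$ in the tower, and $D^{1/n}$ is constant there. Hence $M(K)\le(1/6+o(1))^{n/2}\sqrt D$ along the tower.
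\end{Example}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Let $\delta$ be a totally positive generator of $\mathfrak d^{-1}$, so that $\Nm(\delta)=1/D$. With the inner product $\langle x,y\rangle=\Tr(\delta xy)$ on $K\otimes\R$, the lattice $L=\mathcal O_K$ is unimodular. The inequality of arithmetic and geometric means shows that
\begin{equation}\label{eq:AMGM}
\frac{\Nm(x)^2}{D}\le\bigg(\frac{\langle x,x\rangle}n\bigg)^{n}\qquad(x\in K\otimes\R).
\end{equation}
Applying \eqref{eq:AMGM} to the difference of a point and a nearest lattice point, we get
\[
M(K)\le\big(\mu(L)^2/n\big)^{n/2}\sqrt D.
\]
Applying it to the non-zero elements of $\mathcal O_K$, we see that the minimum of $L$ satisfies $m\ge n/D^{1/n}$. If $D<n^n$, then $m>1$, and the first claim follows from the first item of Theorem~\ref{thm:gap}. If $D^{1/n}\le cn$, then $m\ge1/c$, and for small $c$ the second claim follows from the third item.
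\end{proof}

\end{document}
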